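# Graphs of free groups and flexible stability in permutations

Claude

*Autonomous unpublished manuscript*

### Abstract

We show that attaching a free group to a flexibly stable group along a malnormal family of cyclic subgroups preserves flexible stability in permutations, provided that the result is LERF. Consequently, every hyperbolic graph of free groups with cyclic edge groups is flexibly stable, although some of these groups are not stable.

### Introduction

A *$\delta$-action* of a finitely presented group $G$ on a finite set $X$ assigns a permutation of $X$ to each generator, so that each relator moves at most $\delta|X|$ points. An *$\varepsilon$-correction* of it is an action of $G$ on a set $X'\supseteq X$ with $|X'|\le(1+\varepsilon)|X|$, in which each generator keeps its value at all but $\varepsilon|X|$ points of $X$. The group $G$ is *flexibly stable* if for every $\varepsilon>0$ there is $\delta>0$ such that every $\delta$-action has an $\varepsilon$-correction. It is *stable* if one can also require $X'=X$. Neither property depends on the presentation ([A-P 1], [L-L-M]). A group is LERF if its finitely generated subgroups are closed in the profinite topology.

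Finite, abelian and polycyclic groups are stable ([G-R], [A-P 1], [B-L-T]). Becker and Lubotzky [B-L] introduced flexible stability after proving that infinite sofic groups with property (T) are not stable. Both properties pass to free products. Amalgams over finite subgroups are studied in [L-L], [A-P 2] and [Ge-S]; in particular, virtually free groups are stable.

Much less is known when the edge groups are infinite cyclic. Ioana [Io] proved that $F_2\times\mathbb Z$ and the trefoil group are not flexibly stable. Lazarovich, Levit and Minsky [L-L-M] proved that closed orientable surface groups are flexibly stable, by cutting branched covers along geodesics. We know of no other published example of a flexibly stable one-ended hyperbolic group. The question was open even for the double of a free group along a general maximal cyclic subgroup, which is the simplest case of the stability problem for limit groups raised in [Br, §6].

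Our main result answers this question for all LERF graphs of free groups with cyclic edge groups.

**THEOREM 1.** *Let $G$ be the fundamental group of a finite graph of finitely generated free groups with cyclic edge groups.*

1) *If $G$ is hyperbolic, then $G$ is flexibly stable.*
2) *If $G$ is LERF, then $G$ is flexibly stable if and only if it has no subgroup isomorphic to $F_2\times\mathbb Z$.*
3) *There is a hyperbolic group $G$ of this kind which is not stable.*

Parts 1 and 2 are deduced in Section 1 from a combination theorem, Theorem 2. Part 3 is proved in Section 5. By a theorem of Wise [Wi], a group $G$ as above is LERF if and only if it is *balanced*: no relation $g^{-1}x^pg=x^q$ holds with $x\ne1$ and $|p|\neq|q|$. We do not treat unbalanced groups.

Theorem 1 covers all cyclic amalgams of two free groups, and gives a new proof of the theorem of [L-L-M], with a weaker rate. Theorem 2 can also be iterated. It shows, for instance, that every finitely generated group with the first-order theory of $F_2$ is flexibly stable.

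The method comes from Gitik's work on doubles [Gi 2]. She builds a finite action in two stages. First she grafts finite covers onto a given graph to obtain a precover, using malnormality to keep the grafts from interfering. Then she completes the precover by gluing it to its mirror image. The second stage doubles the number of points, which is too expensive for flexible stability. We observe that a precover whose unglued cycles have bounded length can be completed at a cost proportional to their number. Most of the paper is spent in turning a $\delta$-action into such a precover. The difficulty is that an edge may lie on many cycles, so that repairing one cycle damages others. A sunflower argument confines this damage to a small set.

## 1. Stability of cyclic amalgams

Groups act on the right.

*Definition* 1.1. Nontrivial elements $w_1,\dots,w_m$, $m\geq1$, of a finitely generated free group $F$ are *independent* if none is a proper power and $w_i$ is not conjugate to $w_j^{\pm1}$ for $i\ne j$. Equivalently, $g^{-1}\langle w_i\rangle g\cap\langle w_j\rangle\neq1$ only if $i=j$ and $g\in\langle w_i\rangle$. Given such elements, and elements $h_1,\dots,h_m$ of infinite order in a finitely presented group $H$, the *attachment of $F$ to $H$* is
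$$A=\langle F,H,t_1,\dots,t_m\mid t_i^{-1}w_it_i=h_i,\ 1\le i\le m\rangle .$$

Thus $A$ splits as a graph of groups with two vertex groups $F$ and $H$, with $m$ infinite cyclic edge groups and one trivial edge group. For $m=1$ it is $(F*_{w_1=h_1}H)*\mathbb Z$.

Extra free factors are harmless. A free product is flexibly stable if and only if both factors are: corrections of the factors can be padded with fixed points, and a $\delta$-action of one factor extends trivially to the other. Free products of LERF groups are LERF [Bu].

*Example* 1.2. Independence cannot be dropped. Take $F=\langle a\rangle$, $w_1=a^2$, $H=\langle b\rangle$ and $h_1=b^3$. Then $A$ is the free product of the trefoil group with $\mathbb Z$. It is LERF, but it is not flexibly stable [Io].

The next definition is Gitik's notion of a precover, written in terms of permutations.

*Definition* 1.3. A *precover* of $A$ consists of a finite $F$-set $X$, a finite $H$-set $W$ and, for each $i$, a bijection $t_i$ from a union of $w_i$-cycles in $X$ onto a union of $h_i$-cycles in $W$, such that $(xw_i)t_i=(xt_i)h_i$. These cycles are *glued*. All other cycles of the $w_i$ and the $h_i$ are *free*. A precover without free cycles is *complete*.

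In a complete precover $|X|=|W|$, and any identification of $X$ with $W$ gives an action of $A$. We need three technical results.

**THEOREM 2.4** (the completion theorem). *Suppose that $A$ is LERF. For every $c$ there is $C$ such that a precover with $f$ free cycles, all of length at most $c$, extends to a complete precover with at most $Cf$ additional points.*

**LEMMA 3.2** (the cycle lemma). *There is $c_1$ such that for all $i$ and all $k\geq1$ there is an $F$-set with at most $c_1k$ points in which $w_i$ has a cycle of length $k$, and all other cycles of $w_1,\dots,w_m$ have length at most $c_1$.*

**THEOREM 4.1** (the matching theorem). *There is $c$ such that for every $\varepsilon>0$ there are $n_0$ and $\delta>0$ with the following property. Let $X$ be a finite $F$-set, and let $u_1,\dots,u_m$ be permutations of $X$ such that $xu_i=xw_i$ for all but $\delta|X|$ points. Let $n_0\le n_i\le\varepsilon|X|$ be integers. Then there are an $F$-set $X'\supseteq X$ and subsets $Y_i\subseteq X$ such that:*

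a) *$|X'\setminus X|\le c\varepsilon|X|$, $|X\setminus Y_i|\le c\varepsilon|X|$, and each basis element of $F$ keeps its value at all but $c\varepsilon|X|$ points of $X$;*

b) *the identity map of $Y_i$ extends to a bijection from the union of the $w_i$-cycles in $X'$ which meet $Y_i$ onto the union of the $u_i$-cycles which meet $Y_i$, carrying $w_i$ to $u_i$;*

c) *every other $w_i$-cycle in $X'$ has length $n_i$ or length at most $c$.*

Together they give the combination theorem.

**THEOREM 2.** *Let $A$ be an attachment of a free group to a flexibly stable group $H$. If $A$ is LERF, then $A$ is flexibly stable.*

*Proof.* The constants implied by $O(\cdot)$ in this proof depend only on $A$. Given $\varepsilon>0$, take $n_0$ and $\delta$ from Theorem 4.1. Since $H$ is residually finite, it has a finite quotient $Q$ in which each $h_i$ has order $n_i\geq n_0$.

Consider a $\delta'$-action of $A$ on $X$, with $\delta'$ very small. If $|X|<1/\delta'$, it is an action. So we may assume that $|Q|\le\varepsilon|X|$. Correct the restriction to $H$, and let $F$ and the $t_i$ fix the added points. If $\delta'$ is small enough, this costs $O(\varepsilon|X|)$ and brings us to the following situation: $F$ and $H$ act on $X$, and $u_i=t_ih_it_i^{-1}$ agrees with $w_i$ at all but $\delta|X|$ points.

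Apply Theorem 4.1, and let $W$ be $X$ regarded as an $H$-set. Composing the bijections in b) with the $t_i$ gives a precover $(X',W)$ whose $i$-th gluing map agrees with $t_i$ on $Y_i$. The free cycles of $w_i$ avoid $Y_i$, and those of $h_i$ avoid $Y_it_i$. So their total length is $O(\varepsilon|X|)$.

Add $\lceil 2c\varepsilon|X|/|Q|\rceil$ copies of the $H$-set $Q$ to $W$. All cycles of $h_i$ in these copies have length $n_i$, and there are enough of them to glue to all free $w_i$-cycles of length $n_i$. Next, for each free $h_i$-cycle, add to $X'$ a set given by Lemma 3.2, and glue this cycle.

We have added $O(\varepsilon|X|)$ points. There remain $O(\varepsilon|X|)$ free cycles, all of length at most $\max(c,c_1)$. By Theorem 2.4 the precover can be completed with $O(\varepsilon|X|)$ further points. Identify its two sets by a bijection which is the identity on $X$. The result is an $O(\varepsilon)$-correction. ∎

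*Proof of Theorem* 1, *parts* 1 *and* 2. Hyperbolic groups are balanced and do not contain $\mathbb Z^2$. So part 1 follows from part 2 and [Wi].

Let $G$ be LERF. We may assume that some edge group is nontrivial, since otherwise $G$ is free. Give every edge a stable letter, and let $F$ be the free product of the vertex groups and the stable letters of the trivial edges. The free product of $G$ with a suitable free group then has a presentation
$$\langle F,\ s_e\mid s_e^{-1}w_{i(e)}^{p_e}s_e=w_{j(e)}^{q_e}\rangle$$
with $w_1,\dots,w_m$ independent and $p_eq_e\ne0$. Here we have taken roots of the edge generators and absorbed conjugating elements into the $s_e$. Put
$$H=\langle h_1,\dots,h_m,\ s_e\mid s_e^{-1}h_{i(e)}^{p_e}s_e=h_{j(e)}^{q_e}\rangle ,$$
and let $A$ be the attachment of $F$ to $H$. Eliminating the $h_i$, and replacing $s_e$ by $t_{i(e)}s_et_{j(e)}^{-1}$, shows that $A$ is the free product of $G$ with a free group. So $A$ is LERF, and it suffices to prove part 2 for $A$.

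The group $H$ is a free product of generalized Baumslag–Solitar groups, that is, of graphs of infinite cyclic groups. Each factor is balanced. Hence it is $\mathbb Z$, $\mathbb Z^2$ or the Klein bottle group, or else it is virtually $F_n\times\mathbb Z$ with $n\geq2$ [Le, §2].

Suppose first that every factor is of one of the first three kinds. Then $H$ is stable by [B-L-T], and $A$ is flexibly stable by Theorem 2. We check that $A$ has no subgroup $P\cong F_2\times\mathbb Z$. In the Bass–Serre tree of $A$, independence implies that a nontrivial element fixes at most one edge at each vertex of type $F$. So its fixed set has diameter at most 2. If a generator of the centre of $P$ is elliptic, then $P$ preserves its bounded fixed set and fixes a vertex. This is impossible, as neither $F$ nor $H$ contains $F_2\times\mathbb Z$. If that generator is hyperbolic, then $[P,P]$ fixes its axis, which is also impossible.

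Suppose now that some factor $B$ is virtually $F_n\times\mathbb Z$ with $n\ge2$. By [Io, Theorem C], there are $\delta_k$-actions of $B$ on sets $X_k$, with $\delta_k\to0$, which have no $o(1)$-corrections and in which each nontrivial element fixes $o(|X_k|)$ points. In particular $|X_k|\to\infty$.

The other factors of $H$, and $F$, are residually finite. So they act on $X_k$ with the same property of fixed points: use copies of a slowly growing finite quotient, and fix the remaining points. For every $L$, only $o(|X_k|)$ points now lie on cycles of $w_i$ or $h_i$ shorter than $L$. Cut the cycles of both permutations into paths with $L$ points, and let $t_i$ match these paths as far as possible. If $L\to\infty$ slowly, we obtain $o(1)$-actions of $A$. Corrections of them would restrict to corrections for $B$. Hence $A$ is not flexibly stable. ∎

**COROLLARY 1.4.** *Let $a$ and $b$ be nontrivial elements of finitely generated free groups $F'$ and $F''$ which are not proper powers, and let $p,q\geq1$. Then $F'*_{a^p=b^q}F''$ is flexibly stable if and only if $\min(p,q)=1$ or $p=q=2$.*

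*Proof.* The group is LERF [B-B-S]. In the preceding proof, $H$ is the free product of $\mathbb Z$ with $\langle x,y\mid x^p=y^q\rangle$. The latter group is cyclic or the Klein bottle group exactly in the cases listed. ∎

**COROLLARY 1.5.** *Let $H$ be LERF and flexibly stable, let $h\in H$ have infinite order, and let $w$ generate a maximal cyclic subgroup of $F$. Then $F*_{w=h}H$ is flexibly stable.*

*Proof.* The amalgam is LERF by [Gi 1], so Theorem 2 applies. ∎

**COROLLARY 1.6.** *A finitely generated group with the same first-order theory as $F_2$ is flexibly stable.*

*Proof.* Such a group is a hyperbolic tower ([Se], [K-M]; see [G-L-S]). This means that it is reached from the trivial group by finitely many steps of two kinds, through groups which are all limit groups. The first kind is a free product with $\mathbb Z$ or with a closed hyperbolic surface group. The second glues a compact surface of negative Euler characteristic, along all its boundary curves, to nontrivial elements of the factors of a free decomposition of the previous group.

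Steps of the first kind preserve flexible stability by Theorem 1. The boundary curves of the surface are independent, so a step of the second kind is an attachment, up to a free factor. Limit groups are torsion-free and LERF [Wil], so Theorem 2 applies. ∎

## 2. Preliminaries

In Sections 2–4 we fix a basis $S$ of $F$. We assume that the $w_i$ are cyclically reduced, which only changes the choice of the $t_i$. Put $K=|w_1|+\dots+|w_m|$.

*Definition* 2.1. We draw an $F$-set as a graph with an edge labelled $s$ from $x$ to $xs$, for every point $x$ and every $s\in S$. As in [Gi 2], we call this graph a *cover*. It need not be connected.

Suppose that a finite labelled graph has no vertex with two incoming, or two outgoing, edges of the same label. Extending its partial bijections to permutations completes it to a cover with the same vertices [Hall].

*Definition* 2.2. Write $w_i=a_{i,0}a_{i,1}\cdots$ as a product of letters. A *state* of a cover is a triple $(x,i,j)$, where $x$ is a vertex and $j\in\mathbb Z/|w_i|$. It has *index* $i$ and *position* $(i,j)$. The *step* from this state leads to $(xa_{i,j},i,j+1)$. It has the same index and position as its initial state, and it traverses one edge, forwards or backwards.

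The steps permute the states, and we call the orbits *circuits*. Circuits of index $i$ correspond to cycles of $w_i$. The *length* of a circuit is the length of that cycle, so a circuit of length $k$ has $k|w_i|$ steps. The $|w_i|$ steps from $(x,i,0)$ to $(xw_i,i,0)$, and their initial states, *belong to* $x$.

An edge labelled $s$ is traversed by exactly one step of each position whose letter is $s^{\pm1}$. In particular, it is traversed by at most $K$ steps.

*Definition* 2.3. Let $x\to y$ and $x'\to y'$ be distinct edges with the same label. To *switch* them is to replace them by $x\to y'$ and $x'\to y$.

This is the usual way of joining coset diagrams (compare [Co]). It produces a cover. Two steps of the same position through the two edges exchange their terminal states, and no other step changes.

We now prove the completion theorem. The use of a lattice of boundary data is close to the treatment of finite edge groups in [L-L].

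*Proof of Theorem* 2.4. For a finite $F$-set $X$ and a finite $H$-set $W$, let $\partial(X,W)$ be the integer vector whose $(i,k)$-entry is the number of $k$-cycles of $w_i$ on $X$ minus the number of $k$-cycles of $h_i$ on $W$. In a precover only the free cycles contribute to $\partial$. If $\partial(X,W)=0$, the free cycles can all be glued.

The set $\mathcal M$ of all vectors $\partial(X,W)$ is closed under addition. We claim that it is a group. For a double, where $H=F$ and $h_i=w_i$, this is Gitik's doubling argument: the mirror image satisfies $\partial(W,X)=-\partial(X,W)$.

In general, every subgroup of finite index in $F$ is closed in $A$, so it is the intersection of $F$ with a subgroup of finite index in $A$. Hence $X$ embeds in a finite $A$-set $\Omega$. Since $\partial(\Omega,\Omega)=0$, we have $\partial(\Omega\setminus X,\Omega)=-\partial(X,\emptyset)$. The same argument applies to $W$, and the claim follows.

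The vectors in $\mathcal M$ supported on lengths at most $c$ form a free abelian group of finite rank. Fix a basis of it, and fix pairs of sets realizing each basis vector and its negative. For the given precover, $-\partial$ lies in this group and has $\ell^1$-norm at most $f$. So its coordinates are $O(f)$. Adding the corresponding $O(f)$ pairs makes $\partial$ zero. ∎

## 3. Constructions of covers

In this section we use independence to build covers in which a single circuit can be altered at the expense of a few short ones.

**LEMMA 3.1** (the graft lemma). *For every $s\in S$ there is a finite cover $\Theta_s$ with a base edge labelled $s$ and the following properties.*

1) *The steps through the base edge lie on distinct circuits, called main circuits.*
2) *Each main circuit, of index $i$ say, has three chosen steps of position $(i,0)$. The edges which they traverse are called its handles. The base edge and all the handles are distinct, and are called marked edges.*
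3) *A main circuit has exactly four steps through marked edges. Any other circuit has at most one.*

*Proof.* We start in the Cayley tree of $F$, where circuits run along geodesics and will be called lines. The line through $(x,i,0)$ has stabilizer $x\langle w_i\rangle x^{-1}$ under left multiplication.

Two distinct lines share at most $R=K^2$ edges. Otherwise there would be two shared edges at which the two lines have the same pair of positions. The element of $F$ carrying the first edge to the second would stabilize both lines, contrary to independence.

Choose a base edge labelled $s$. The steps through it lie on distinct lines. On each of these main lines choose three handles of the required position, separated from the base edge and from one another by more than $2R$ edges. A main line contains no handle of another main line. The segment joining two handles shares more than $R$ edges with the main line of the first, so no other line contains both. Thus 1)–3) hold in the tree.

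Only finitely many lines pass through marked edges. The lines through $(x,i,0)$ and $(y,i,0)$ have the same image in $F/N$ exactly when $x^{-1}y\in\langle w_i\rangle N$. Cyclic subgroups of $F$ are closed in the profinite topology [Hall]. So there is a normal subgroup $N$ of finite index for which these lines have distinct images, and so do the marked edges. Take $\Theta_s=F/N$. ∎

We prove the cycle lemma with one addition: *the circuit of length $k$ traverses some edge, which we call the socket, exactly once, and does so in position $(i,0)$.*

*Proof of Lemma* 3.2. Choose a main circuit of index $i$ in some $\Theta_s$, and let $g$ be its length. Write $k=qg+r$ with $q\geq0$ and $1\le r\le g$.

Complete the circle labelled $w_i^r$ to a cover on $r|w_i|$ vertices. The circle is a circuit of length $r$, and its first edge is a socket. Now repeat the following operation $q$ times. Take a new copy of $\Theta_s$, switch the current socket with the first handle of the chosen main circuit, and use its second handle as the new socket.

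Each switch merges the distinguished circuit with the chosen main circuit, so its length ends up equal to $k$. By Lemma 3.1, every other circuit takes part in at most one switch, and each switch involves at most $2K$ circuits. Hence all other circuits have bounded length. ∎

Let $E$ be a set of edges in a finite cover. Deleting the steps through $E$ breaks the circuits which meet $E$ into paths of states. We call these paths *arcs*; an arc may consist of a single state. There are at most $K|E|$ arcs. The next lemma says that they can be reconnected at will.

**LEMMA 3.3** (the linking lemma). *There is $c_2$ with the following property. Let $E$ be a set of edges in a finite cover $X$, and let $\pi$ be a permutation of the arcs which preserves the index. For each arc $\alpha$, of index $i$ say, let $\ell(\alpha)\geq c_2$ be an integer congruent modulo $|w_i|$ to $j'-j$, where $\alpha$ ends in position $(i,j)$ and $\pi(\alpha)$ begins in position $(i,j')$. Then there is a cover $X'$, containing all vertices of $X$ and all its edges outside $E$, such that:*

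1) *$|X'\setminus X|\le c_2\sum_\alpha\ell(\alpha)$;*
2) *exactly $\ell(\alpha)$ steps lead from the last state of $\alpha$ to the first state of $\pi(\alpha)$, and the intermediate states are at new vertices;*
3) *every circuit lying entirely on new vertices has length at most $c_2$.*

*Proof.* We may assume that each edge of $E$ is traversed by some step. Let $\pi_0(\alpha)$ be the arc which follows $\alpha$ in $X$.

For each edge of $E$, with label $s$ say, take a new copy of $\Theta_s$ and switch this edge with the base edge. By 1) of Lemma 3.1, the step from $\alpha$ to $\pi_0(\alpha)$ is replaced by a detour $P_\alpha$ around one main circuit. Number the three handles of $P_\alpha$ in the order in which it meets them. All other steps through these handles lie on circuits which are not main.

Every permutation is a product of two permutations of order at most 2. So we can write $\pi=\pi_0\circ\sigma_2\circ\sigma_1$, where $\sigma_1$ and $\sigma_2$ preserve the index and have order at most 2. For each transposition $(\alpha\ \beta)$ of $\sigma_1$, switch the first handles of $P_\alpha$ and $P_\beta$. Do the same for $\sigma_2$ with the second handles.

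The path leaving $\alpha$ now follows $P_\alpha$ to its first handle, then $P_{\sigma_1(\alpha)}$ to its second handle, and then $P_{\sigma_2\sigma_1(\alpha)}$ to its end. So it arrives at $\pi(\alpha)$, and it passes through exactly one third handle. Its number of steps $\ell_0$ is bounded, and we take $c_2$ larger than this bound.

By the congruence condition, $\ell(\alpha)-\ell_0=k|w_i|$ with $k\geq1$. Switch the third handle on this path with the socket of a new cover given by Lemma 3.2 for this $k$. The path now has $\ell(\alpha)$ steps, and the other paths are unchanged. This proves 2), and 1) is clear.

The remaining circuits are formed from circuits of the covers $\Theta_s$ which are not main, and from the short circuits in Lemma 3.2. Each of these takes part in at most one switch. This gives 3), after enlarging $c_2$. ∎

## 4. Matching the cycles

Cutting an edge affects every circuit through it, and the linking lemma always lengthens a circuit at a cut. To restore the length, we cut the same circuit several times and discard the part between the first cut and the last. So we need a small family of segments of circuits, each containing many cuts, such that no cut touches a long circuit outside the family. Lemma 6.1 provides it.

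*Proof of Theorem* 4.1. The constants implied by $O(\cdot)$ in this proof depend only on $w_1,\dots,w_m$. Put $N=|X|$. Take $L>c_2$ as in Lemma 6.1, for the parameters $K$, $p=c_2$ and $\gamma=\varepsilon$. Put $n_0=5L$ and $\delta=\varepsilon/L$.

**The choice of the cuts.** Call a point $x$ *defective* for $i$ if $xu_i\neq xw_i$. Call a cycle of $w_i$ *short* if its length is less than $L$. Divide each of the other cycles into *blocks* of consecutive points, each with at least $L$ and fewer than $2L$ points. Let $V$ be the set of all blocks of all indices, so that $|V|\le mN/L$.

For an edge $e$, let $B(e)\subseteq V$ consist of the blocks which have a step through $e$. Then $|B(e)|\le K$. The steps of position $(i,0)$ traverse distinct edges, so each block lies in $B(e)$ for at least $L$ edges $e$.

Form a set $E_0$ by choosing one edge on the circuit of each short cycle which contains a defective point. Let $D\subseteq V$ consist of the blocks which contain a defective point, their two neighbours along their cycles, and the members of $B(e)$ for $e\in E_0$. Both $|E_0|$ and $|D|$ are $O(\varepsilon N/L)$.

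Lemma 6.1 gives a set of blocks $Z\supseteq D$ with $|Z|=O(\varepsilon N/L)$. For each $I\in Z$, it allows us to choose $c_2$ edges $e$ with $I\in B(e)\subseteq Z$. Let $E$ consist of these edges and $E_0$. Then:

- $|E|=O(\varepsilon N/L)$;
- each block in $Z$ has at least $c_2$ steps through $E$;
- a block outside $Z$ has no step through $E$.

Let $Y_i$ be the union of the blocks of index $i$ outside $Z$ and the short cycles of $w_i$ with no step through $E$. It contains no point defective for $i$, and
$$|X\setminus Y_i|\le 2L|Z|+KL|E|=O(\varepsilon N).$$

Call an arc of index $i$ *live* if it contains a state belonging to a point of $Y_i$, and *dead* otherwise. We now define the data $\pi$ and $\ell$ of the linking lemma.

**The live arcs.** Fix $i$. A *gap* is a sequence $J=(z_1,\dots,z_n)$ of consecutive points of a $u_i$-cycle, all outside $Y_i$, which is preceded by a point $y\in Y_i$ and followed by a point $y'\in Y_i$.

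We claim that $J$ begins with a whole block $I\in Z$ and ends with a whole block $I'\in Z$. Since $y$ is not defective, $z_1=yw_i$. A short cycle lies entirely inside or entirely outside $Y_i$. So $y$ ends a block outside $Z$, and $z_1$ begins the next block $I\in Z$. The block $I$ has a neighbour outside $D$, so it has no defective point. Hence it is an initial segment of $J$.

Similarly, $y'w_i^{-1}$ lies in the same short cycle or block as $y'$, or in the preceding block. In each case it is not defective, so it equals $z_n$. Thus $z_n$ ends a block $I'\in Z$ without defective points, and $I'$ is a final segment of $J$. This proves the claim. Note that either $I=I'=J$, or $I$ and $I'$ are disjoint.

Let $\alpha_J$ and $\beta_J$ be the arcs containing $(y,i,0)$ and $(y',i,0)$. The arc $\alpha_J$ ends $a$ steps after $(z_1,i,0)$, at the first step of $I$ through $E$. The arc $\beta_J$ begins $b$ steps before $(y',i,0)$, just after the last step of $I'$ through $E$. Put
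$$\pi(\alpha_J)=\beta_J,\qquad \ell(\alpha_J)=n|w_i|-a-b .$$
The steps of $I$ through $E$ are counted in neither $a$ nor $b$, so $\ell(\alpha_J)\geq c_2$. The congruence condition holds by construction.

No arc runs through a whole block of $Z$. So each live arc contains exactly one maximal run of consecutive points of $Y_i$. Each such run is followed by one gap and preceded by one gap. Hence $\pi$ is a permutation of the live arcs of index $i$. The sum of $\ell$ over these arcs is at most $|w_i|\,|X\setminus Y_i|=O(\varepsilon N)$.

**The dead arcs.** A dead arc of index $i$ lies in a short cycle or in at most two blocks, so it has fewer than $4L|w_i|$ steps. Divide these arcs into groups of $q_i=\lfloor n_i/5L\rfloor$, with at most one smaller group. Let $\pi$ permute each group cyclically.

At first give each dead arc the least admissible value of $\ell$, which is less than $c_2+|w_i|\le L|w_i|$. The arcs and links of a group then have at most $n_i|w_i|$ steps in total, and this total is divisible by $|w_i|$. Increase one value of $\ell$ in each group to make the total exactly $n_i|w_i|$. Since $q_i\geq n_i/10L$, the sum of $\ell$ over the dead arcs of index $i$ is at most
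$$\Big(\frac{K|E|}{q_i}+1\Big)n_i|w_i|\le\big(10KL|E|+n_i\big)|w_i|=O(\varepsilon N).$$

**The new cover.** Let $X'$ be given by Lemma 3.3. The estimates above prove a).

For $y\in Y_i$, the steps belonging to $y$ are unchanged, so $yw_i=yu_i$ in $X'$. For every gap, $w_i$ now leads from $z_1$ to $y'$ in exactly $n$ moves, without meeting $Y_i$ on the way. So $w_i$ on $X'$ and $u_i$ on $X$ have the same first return map to $Y_i$, and the same return times. This proves b).

A circuit of $X$ of index $i$ with no step through $E$ corresponds to a cycle contained in $Y_i$. So every other cycle of $w_i$ in $X'$ either comes from a group of dead arcs, and has length $n_i$, or lies on new vertices, and has length at most $c_2$. This proves c). ∎

## 5. A hyperbolic group which is not stable

We prove part 3 of Theorem 1. As in [B-L], we delete one point from a transitive action of a group with property (T). The new ingredient is that suitable long relators then move many more points than a short one does. We make them conjugate to the short one.

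Let $\Lambda=\mathrm{SL}_3(\mathbb Z)$. Write $\Lambda=F/R$, where $F$ is free on a finite set $S$ with $|S|\geq3$, and $S$ contains an element $r\in R$. We use two standard consequences of property (T); see [B-H-V].

i) There is $\kappa>0$ such that $\sum_{s\in S}|Ps\triangle P|\geq\kappa|P|$ for every finite transitive $\Lambda$-set $X$ and every $P\subset X$ with $|P|\le|X|/2$.

ii) Every conditionally negative definite function on $\Lambda$ is bounded.

Let $X$ be a finite transitive $\Lambda$-set, and let $X'$ be a nonempty $F$-set with $|X'|=|X|-1$. An *error* of an injection $\psi:X'\to X$ is a pair $(y,s)\in X'\times S$ with $\psi(ys)\neq\psi(y)s$. Let $e(X',X)$ be the least number of errors of an injection. By transitivity, $e(X',X)\geq1$.

**LEMMA 5.1.** *There are a finite set $U\subset R$ and $\varepsilon>0$ such that, whenever $e(X',X)\le\varepsilon|X|$, some element of $U$ moves more than $3e(X',X)$ points of $X'$.*

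*Proof.* Enumerate $R=\{r_1,r_2,\dots\}$. Let $U_n$ consist of the products $r_1^{\epsilon_1}\cdots r_n^{\epsilon_n}$ with $\epsilon_j\in\{0,1\}$. Suppose that the lemma fails. Then there are pairs $(X_n',X_n)$ with $e_n=e(X'_n,X_n)\le|X_n|/n$, such that every element of $U_n$ moves at most $3e_n$ points. Let $\psi_n$ have $e_n$ errors.

Let $B_n\subseteq X_n'$ be the set of points moved by at least one of $r_1,\dots,r_n$. A point of $B_n$ is moved by at least half of the $2^n$ products, as one sees by varying the exponent of the first $r_j$ which moves it. Hence $|B_n|\le6e_n$.

Let $F$ act diagonally on $X_n'\times X_n$, and put
$$\Delta_n=\{(y,\psi_n(y)):y\notin B_n\},\qquad \varphi_n(g)=|\Delta_ng\triangle\Delta_n|/e_n .$$
Then $\varphi_n(s)\le14$ for $s\in S$. After passing to a subsequence, the conditionally negative definite functions $\varphi_n$ converge pointwise to a function $\varphi$. Each element of $R$ fixes $\Delta_n$ for large $n$, so $\varphi$ is a function on $\Lambda$. By ii), $\varphi\le M$ for some $M$.

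Write $\varphi(g)=\|vg-v\|^2$ for an affine isometric action of $\Lambda$ on a Hilbert space. The orbit of $v$ is bounded, so its closed convex hull contains a fixed point. Fix a small $\eta>0$. There is a finitely supported probability measure $\mu$ on $F$ such that $\xi=\sum\mu(g)\,vg$ satisfies $\|\xi s-\xi\|<\eta$ for all $s\in S$.

Put $\xi_n=\sum\mu(g)\,\mathbf 1_{\Delta_ng}$. The number $\|\xi s-\xi\|^2$ is a linear combination of values of $\varphi$, and $\|\xi_ns-\xi_n\|_2^2/e_n$ is the same combination of values of $\varphi_n$. So for large $n$,
$$\|\xi_ns-\xi_n\|_2\le\eta\sqrt{e_n},\qquad\|\xi_n-\mathbf 1_{\Delta_n}\|_1\le(M+1)e_n .$$
The constants implied by $O(\cdot)$ below do not depend on $\eta$ or $n$.

For $1/2<\tau<2/3$ let $\Delta^\tau=\{\xi_n>\tau\}$. The row and column sums of $\xi_n$ are at most 1, so $\Delta^\tau$ is the graph of a partial injection from $X_n'$ to $X_n$. It differs from $\Delta_n$ only on the set $T=\{|\xi_n-\mathbf 1_{\Delta_n}|\geq1/3\}$, which has $O(e_n)$ elements. Hence $\Delta^\tau s\triangle\Delta^\tau$ lies in the set $T_s=T\cup Ts\cup(\Delta_ns\triangle\Delta_n)$, which also has $O(e_n)$ elements. By the Cauchy–Schwarz inequality,
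$$\int_{1/2}^{2/3}|\Delta^\tau s\triangle\Delta^\tau|\,d\tau\le|T_s|^{1/2}\,\|\xi_ns-\xi_n\|_2=O(\eta e_n).$$
Choose $\tau$ with $\sum_s|\Delta^\tau s\triangle\Delta^\tau|=O(\eta e_n)$.

Let $P\subset X_n$ be the complement of the image of this partial injection. Then $|P|\le1+|B_n|+|T|=O(e_n)$, which is at most $|X_n|/2$ for large $n$. Also $\sum_s|Ps\triangle P|=O(\eta e_n)$. So i) gives $|P|=O(\eta e_n)$.

Since $|X_n'|=|X_n|-1$, the partial injection is undefined at only $|P|-1$ points. Extending it arbitrarily gives an injection with $O(\eta e_n)$ errors. For small $\eta$ this contradicts the minimality of $e_n$. ∎

*Proof of Theorem* 1, *part* 3. We first write each $u\in U$ as a product of three elements of $R$, so that all these factors, together with $r$, are independent.

Since $\Lambda$ is perfect, $R$ maps onto the abelianization $\mathbb Z^S$ of $F$. Let $u$ have image $(a,b,c,\dots)$. Choose the first two factors with images $(1,0,k,0,\dots)$ and $(a-2,1,2k,0,\dots)$. The third then has image $(1,b-1,c-3k,\dots)$. These three vectors are primitive. If $k$ is large, they differ up to sign from one another, from the image of $r$, and from all vectors chosen earlier. This ensures independence.

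Let $v_1,\dots,v_m$ be all the factors, and put
$$G=\langle F,t_1,\dots,t_m\mid t_j^{-1}v_jt_j=r,\ 1\le j\le m\rangle .$$
By independence, a nontrivial element fixes no path of length 3 in the Bass–Serre tree. So $G$ is hyperbolic [B-F].

The group $G$ maps onto $\Lambda$, with $t_j\mapsto1$. Take a large finite transitive $\Lambda$-set $X$ and delete one point, letting each generator skip that point. This gives an $O(1/|X|)$-action of $G$ on the remaining set $X'$.

If $G$ were stable, then for large $X$ we could correct this to an action on $X'$ with $e=e(X',X)\le\varepsilon|X|$. The generator $r$ acts trivially on $X$, so it moves at most $e$ points of $X'$. Each $v_j$ is conjugate to $r$ in $G$, so it also moves at most $e$ points. Then every $u\in U$ moves at most $3e$ points, contrary to Lemma 5.1. ∎

## 6. The Sunflower Lemma

A *sunflower* is a family of sets in which any two members have the same intersection, called the *core*. The *petals*, obtained by removing the core from the members, are disjoint. Erdős and Rado [E-R] proved that among more than $K!\,M^K$ distinct sets of size at most $K$ there is a sunflower with $M$ members.

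**LEMMA 6.1.** *Let $K,p\geq1$ and $\gamma>0$. Every sufficiently large $L$ has the following property. Let $V$ be a finite set, and let $(B(e))$ be a finite indexed family of subsets of $V$ of size at most $K$. Suppose that each element of $V$ lies in $B(e)$ for at least $L$ indices $e$. Then every $D\subseteq V$ is contained in a set $Z\subseteq V$ such that*

1) *$|Z|\le K|D|+\gamma|V|$;*
2) *for each $z\in Z$ there are at least $p$ indices $e$ with $z\in B(e)\subseteq Z$.*

*Proof.* Put $\eta=\min(1/2,\gamma/2K)$ and $M=\lceil4pK\eta^{-K-1}\rceil$, and let $L>K!\,M^{K+1}$.

For each $v\in V$, either some set containing $v$ occurs $M$ times in the family, or more than $K!\,M^K$ distinct sets contain $v$. In both cases there are $M$ indices whose sets form a sunflower with a core $C(v)$ containing $v$. In the first case the petals are empty. Fix such a sunflower for each $v$.

Choose $Z_0\subseteq V$ by including each element independently with probability $\eta$. Call $v$ *unlucky* if fewer than $p$ of its petals lie in $Z_0$. The petals lie in $Z_0$ independently, each with probability at least $\eta^K$. By Chebyshev's inequality, $v$ is unlucky with probability at most $4/(M\eta^K)\le\eta/(pK)$.

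Let $Z_1$ be the union of $D$, $Z_0$, and $p$ petals of each unlucky element. Its expected size is at most $|D|+2\eta|V|$. Fix an outcome satisfying this bound. Every element of $V$ now has at least $p$ petals inside $Z_1$.

Put $Z=\bigcup_{v\in Z_1}C(v)$. Then $Z\supseteq Z_1\supseteq D$, and 1) holds. If $z\in Z$, then $z\in C(v)$ for some $v\in Z_1$. The $p$ members of the sunflower of $v$ whose petals lie in $Z_1$ contain $z$ and are contained in $Z$. This proves 2). ∎

*Remark* 6.2. Here $L$ can be taken polynomial in $1/\gamma$. In part 1 of Theorem 1, the group $H$ is free and each $h_i$ is conjugate to a power of a basis element. So the quotient $Q$ in the proof of Theorem 2 can be cyclic of order $O(L)$. Thus for hyperbolic $G$ the proof gives $\delta$ bounded below by a constant times a power of $\varepsilon$.
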